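\documentclass[12pt,a4paper,twoside,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem}

\newcommand{\MM}{\mathcal{M}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\td}[1]{\widetilde{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sech}{sech}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem*{Claim1}{Claim 1}
\newtheorem*{Claim2}{Claim 2}
\numberwithin{equation}{section}

\title[Curvature decay and diameter growth]{Optimal curvature decay and diameter growth in 3 dimensional Ricci flow}
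\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bamler proved that a $3$ dimensional Ricci flow with surgery eventually becomes non-singular and satisfies $|{\Rm}| < Ct^{-1}$, where $C$ is not explicit and depends on the flow.
We prove the optimal form of this estimate: on every closed $3$-manifold, $|{\sec}| \leq (\frac12 + o(1)) t^{-1}$.
We also show, without any diameter assumption, that the Seifert regions of the flow collapse to hyperbolic orbifolds.

On the other hand, we construct on every oriented circle bundle over an oriented surface of genus $\geq 2$ a Ricci flow whose diameter grows at least like $\sqrt{t} \log t$.
So the expected bound $\diam = O(\sqrt t)$ fails in both Thurston geometries for which it was still open.
These flows also violate the lower Ricci curvature bound proposed by Bamler.
\end{abstract}

\maketitle
\tableofcontents

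\section{Introduction}
\subsection{Statement of the main result}
In this paper we determine the best constant in the curvature decay of $3$ dimensional Ricci flows with surgery.
Informally, our main result reads as follows; the precise version is Theorem \ref{Thm:main}.

\begin{quote}
\textit{Let $(M,g)$ be any closed, orientable $3$ dimensional Riemannian manifold. \\
Then, as $t \to \infty$, the sectional curvatures of the Ricci flow with surgery starting from $(M,g)$ are bounded in absolute value by $(\frac12 + o(1)) t^{-1}$.
The constant $\frac12$ cannot be lowered.}
\end{quote}

Perelman (\cite{Per1}, \cite{Per2}) constructed the Ricci flow with surgery and showed that its thick part becomes hyperbolic.
In \cite{Bam1}, Bamler proved under a topological condition $\mathcal{T}_2$ that the surgeries stop and that $|{\Rm}| < C t^{-1}$ for large $t$.
He removed this condition in the series of papers beginning with \cite{Bam2}, which also gives a coarse description of the thin part.
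The constant $C$ in these results is not explicit and is allowed to depend on the flow.

Finer information has so far been tied to a diameter bound or to a symmetry.
Lott (\cite{Lot1}) showed that if $\diam_t M = O(\sqrt t)$, then the rescaled flow on the universal cover approaches a homogeneous expanding soliton.
Lott and Sesum (\cite{LS}) analyzed warped products and flows with a local $T^2$-symmetry.
Recently, Lott (\cite{Lot2}) established the diameter bound on manifolds of type $\IR^3$, Nil and Sol.
This left open the geometries $\IH^2 \times \IR$ and $\td{SL}(2, \IR)$, as well as all manifolds with a non-trivial geometric decomposition.
On the latter the diameter bound is known to be false.

We now state our results.
The terminology for Ricci flows with surgery is that of \cite[section 2]{Bam1}.

\begin{Theorem} \label{Thm:main}
For every surgery model there is a continuous function $\delta : [0, \infty) \to (0, \infty)$ with the following property.
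Let $\MM$ be a Ricci flow with surgery on $[0, \infty)$ that has normalized initial conditions and is performed by $\delta(t)$-precise cutoff.
Then $\MM$ has finitely many surgeries, and there is a function $\varepsilon(t) \to 0$ such that on $\MM(t)$, for large $t$,
\begin{equation} \label{eq:main}
 |{\sec_t}| \leq \big( \tfrac12 + \varepsilon(t) \big) t^{-1} \qquad \text{and} \qquad \Ric_t \geq - \big( \tfrac34 + \varepsilon(t) \big) t^{-1} .
\end{equation}
If the geometric decomposition of a component of $\MM(t)$, for large $t$, contains a Seifert piece with hyperbolic base, then $t \min \sec_t \to - \frac12$.
\end{Theorem}

The finiteness of the number of surgeries is Bamler's theorem; the other assertions are new.
A Ricci flow is called \emph{immortal} if it is non-singular and defined for all $t \geq 0$.

\begin{Corollary} \label{Cor:immortal}
Every immortal Ricci flow on a closed, connected $3$-manifold $M$ satisfies (\ref{eq:main}) and $\diam_t M \leq t^{1/2 + o(1)}$.
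\end{Corollary}

In the course of the proof we identify the geometry of the Seifert regions.

\begin{Theorem} \label{Thm:Seifert}
Let $(M, (g_t))$ be an immortal Ricci flow on a closed, connected, orientable $3$-manifold and let $x_k \in M$, $t_k \to \infty$.
Assume that $(M, t_k^{-1} g_{t_k}, x_k)$ converges in the pointed Gromov-Hausdorff sense to a $2$ dimensional space $X$.
Then $X$ is a complete orbifold of finite area and constant curvature $-\frac12$.
Moreover, the lifts of the flows $t_k^{-1} g_{t_k t}$ to the universal cover subconverge to a flow that is locally isometric to $2t g_{\IH^2} + dz^2$.
\end{Theorem}

One might expect that on a Seifert manifold $X$ is always the whole base orbifold.
This is not the case.

\begin{Theorem} \label{Thm:example}
Let $M$ be an oriented circle bundle over a closed, oriented surface of genus $\geq 2$.
Then there are an immortal Ricci flow on $M$ and a constant $c > 0$ such that
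\[ \diam_t M \geq c \sqrt{t} \log t \quad \text{for large $t$} \qquad \text{and} \qquad \liminf_{t \to \infty} \; t \min \Ric_t < - \tfrac12 . \]
\end{Theorem}

The paper is organized as follows.
In section \ref{sec:prelim} we deduce the structure of blowdown limits from \cite{Bam2}.
Section \ref{sec:tools} contains our two main tools, a Harnack inequality and a rigidity result.
They are applied in section \ref{sec:main}.
Theorem \ref{Thm:example} is proved in section \ref{sec:example}, which only relies on the equations in subsection \ref{subsec:eqns}.

\subsection{Remarks on Bamler's questions}
Question 1.8 of \cite{Bam2} asks whether the bases of the Seifert regions approach standard metrics.
Theorem \ref{Thm:Seifert} answers this affirmatively.
It was known under the diameter bound (\cite{Lot1}) and for warped products (\cite[Theorem 1.1(iv)]{LS}).

Question 1.7 asks whether $\diam_t M = O(\sqrt t)$ whenever $M$ consists of a single geometric piece; see also \cite[subsection 1.4]{Lot2}.
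Theorem \ref{Thm:example} gives a negative answer, both for $\IH^2 \times \IR$ and for $\td{SL}(2, \IR)$.
Hence the decomposition produced by the flow need not be minimal, which answers Question 1.6.
It also shows that the term $o(1)$ in the diameter bound of Corollary \ref{Cor:immortal} is needed.

Question 1.9 asks whether asymptotically $-\frac12 \leq t \sec \leq \frac14$ and $-\frac12 \leq t \Ric \leq \frac16$.
We prove the first of these four inequalities and disprove the third.
We do not decide the other two: our upper bound on $t \sec$ is $\frac12$.
We also do not know whether the constant $\frac34$ in (\ref{eq:main}) is optimal on closed manifolds.
It is optimal among the symmetric flows to which we reduce the problem (Example \ref{Ex:solitons}).

\subsection{Outline of the proof}
By Bamler's work, the rescaled flows $t_k^{-1} g_{t_k t}$ subconverge, for any choice of basepoints, to a flow defined for all $t \in (0, \infty)$.
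The limit is hyperbolic, or invariant under an $\IR^2$-action, or it has a Killing field whose orbit space has area $\leq A_0 t$.
The difficulty is that in the last two cases the orbit space may be non-compact.

In the second case the limit need not be homogeneous, and we do not classify it.
Instead, we observe that the rescaled second fundamental form of the orbits solves an equation of Ginzburg-Landau type.
For this equation we prove a sharp gradient estimate, which bounds the curvature.
The estimate is modeled on those of Modica (\cite{Mod}) and Smyrnelis (\cite{Smy}) for elliptic equations.

In the third case we use Lott's variant (\cite[section 4]{Lot1}) of the expander entropy of Feldman, Ilmanen and Ni (\cite{FIN}).
The area bound shows that the entropy has a finite limit as $t \to 0$.
We bound this limit from below by a topological quantity, which by Gau\ss-Bonnet is also an upper bound at positive times.
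So the entropy is constant.

For Theorem \ref{Thm:example} we start with a hyperbolic surface that has a short separating geodesic, and we give the fibers different lengths on its two sides.
Diffusion through the collar tends to equalize these lengths, but their gradient pinches the collar.
We show that the pinching wins.
A related degeneration of collars occurs in the Teichm\"uller harmonic map flow (\cite{RTZ}).

\section{Preliminaries on blowdown limits} \label{sec:prelim}
\subsection{Bamler's description of the flow at large times}
We will use the following parts of \cite[Theorems 1.1 and 1.4]{Bam2}.
They apply in particular to immortal flows on closed, orientable manifolds, since these can be normalized by rescaling.
A metric is called \emph{$\mu$-close} to another one if it is so in the $C^{[\mu^{-1}]}$-sense.

\begin{Theorem}[Bamler] \label{Thm:Bamler}
For a suitable function $\delta(t)$, every flow $\MM$ as in Theorem \ref{Thm:main} has finitely many surgeries.
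Let $(M, (g_t))$ be a component of the flow after the last surgery and set $\hat g_t = t^{-1} g_t$.
Then $M$ is aspherical, $|{\Rm_t}| < C t^{-1}$ for large $t$, and one of the following holds for some function $\varepsilon(t) \to 0$.
\begin{enumerate}[label=(\Roman*)]
\item $\hat g_t$ converges to a metric of curvature $-\frac14$, or $g_t$ converges to a flat metric.
\item On a finite cover, $\hat g_t$ is $\varepsilon(t)$-close to a metric that is either a quotient of a left-invariant metric on Nil of diameter $< \varepsilon(t)$, or is invariant under the local $T^2$-action of a torus bundle over a circle whose fibers have diameter $< \varepsilon(t)$.
\item There is a constant $A_0$, and for every $\mu > 0$ there are $c_\mu, C_\mu > 0$, such that for large $t$ the metric $\hat g_t$ is $\mu$-close to a metric $g'$, and $M$ is cut along incompressible tori into pieces of three types:
\begin{enumerate}[label=$-$]
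\item \emph{Torus pieces} have diameter $> \mu^{-1}$.
Each of them, or a double cover, is a product $T^2 \times I$ on which $g'$ is $T^2$-invariant.
The orbits have diameter $< \mu$ and second fundamental form $< C_\mu$.
\item \emph{Hyperbolic pieces} have diameter $< C_\mu$.
On them $\hat g_t$ approaches a truncation of one of finitely many complete metrics of finite volume and curvature $-\frac14$.
\item \emph{Seifert pieces} have diameter $< C_\mu$, and on them $g'$ is $\varepsilon(t)$-close to $\hat g_t$ in $C^{[\mu^{-1}]}$.
Their fibers are the orbits of a local $g'$-isometric circle action and have diameter $< \varepsilon(t)$ and geodesic curvature $< C_\mu$.
Each base is an orbifold with cone singularities, of area $> c_\mu$ and with curvature bounded by $C_\mu$.
The total area of the bases is $< A_0$.
\end{enumerate}
\end{enumerate}
\end{Theorem}

\subsection{Ricci flows with a Killing field} \label{subsec:eqns}
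Let $Y$ be a nowhere vanishing vector field that is Killing for all metrics of a $3$ dimensional Ricci flow.
Locally we can write
\[ g = h + e^{2u} \omega^2, \qquad \omega(Y) = 1, \qquad d\omega = e^{-u} \phi \, dV, \]
where $h$ is the metric on the orbit space and $dV$ is its area form.
Denote the scalar curvature of $h$ by $R$.
The horizontal part of the Ricci tensor of $g$ is
\begin{equation} \label{eq:Richor}
 \tfrac12 (R - \phi^2) h - \nabla^2 u - du \otimes du .
\end{equation}
After pulling back by the diffeomorphisms generated by $-\nabla u$, the Ricci flow becomes (compare with \cite[section 4]{Lot1})
\begin{equation} \label{eq:reduced}
\begin{aligned}
 \partial_t h &= - (R - \phi^2) h + 2 \, du \otimes du, \\
 \partial_t u &= \triangle u - \tfrac12 \phi^2, \\
 \partial_t \phi &= \triangle \phi + \big( R + 2 \triangle u - 2 |\nabla u|^2 - \tfrac32 \phi^2 \big) \phi .
\end{aligned}
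\end{equation}
In particular, $\partial_t \, dV = - (R - |\nabla u|^2 - \phi^2) \, dV$.

A bound on $|\nabla Y| / |Y|$ is equivalent to bounds on $|\nabla u|$ and $|\phi|$.
Since $\nabla^2 Y = \Rm * \, Y$, such a bound and bounds on the derivatives of the curvature of $g$ control all derivatives of $du$, $\phi$ and $R$.

\subsection{The structure of the limits}
Let $(M, (g_t))$ be as in Theorem \ref{Thm:Bamler}, let $x_k \in M$ and $t_k \to \infty$, and set $g^k_t = t_k^{-1} g_{t_k t}$.

\begin{Proposition} \label{Prop:limits}
After passing to a subsequence, the pointed lifts of the flows $g^k_t$ to the universal cover $\td M$ converge to a complete Ricci flow $(N, (g^\infty_t)_{t > 0})$ with $|{\Rm}| \leq C t^{-1}$.
The deck groups converge to a closed group $\Gamma$ of isometries of all $g^\infty_t$, and $(M, g^k_1, x_k)$ converges to $X = N / \Gamma$.
Moreover:
\begin{enumerate}[label=(\alph*)]
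\item If $\dim X = 3$, then $\sec \equiv - \frac1{4t}$ on $N$.
\item If $\dim X \leq 1$, then $N = \IR \times \IR^2$ and
\begin{equation} \label{eq:T2form}
 g^\infty_t = \lambda^2 (y,t) \, dy^2 + G_{ij} (y,t) \, dx^i dx^j .
\end{equation}
Unless $X$ is a point, $\Gamma$ contains the translations of $\IR^2$.
\item If $\dim X = 2$, then the Lie algebra of $\Gamma$ is spanned by a nowhere vanishing field $Y$, and $X$ is an orbifold with cone singularities whose universal cover $\td X$ is a plane.
There are constants $c, C, A_0 > 0$ such that for all $t > 0$
\begin{equation} \label{eq:Sbounds}
 |\nabla Y| \leq C t^{-1/2} |Y|, \qquad \area_t X \leq A_0 t, \qquad \operatorname{inj}_t \td X \geq c \sqrt t .
\end{equation}
\end{enumerate}
\end{Proposition}

\begin{proof}
We first consider case (III) of Theorem \ref{Thm:Bamler}.
Fix a small $\mu_0$ and consider the decomposition for $\mu = \mu_0$.
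By incompressibility, each component of the preimage of a torus piece in $\td M$ is a slab $I \times \IR^2$, on which $g' = ds^2 + G(s)$.
The bound on the second fundamental form shows that every part of unit width of this slab is uniformly bilipschitz to a Euclidean slab.
The fibers of a Seifert piece have infinite order in $\pi_1(M)$, so they lift to lines.
By the coarea formula, a ball of radius $C_{\mu_0} + 1$ around any point above such a piece has $g'$-volume at least $c_{\mu_0}$.
Hyperbolic pieces are non-collapsed.
So $(\td M, \hat g_t)$ is uniformly non-collapsed, and the limits exist by Hamilton's compactness theorem.

If $\dim X = 3$, then (a) is Perelman's description of the thick part (\cite[7.3]{Per2}).

Let $\dim X \leq 1$.
For every fixed $\mu$, the distance from $x_k$ to the hyperbolic and Seifert pieces goes to infinity, since otherwise $\dim X \geq 2$.
By a diagonal argument, larger and larger balls around $x_k$ lie in torus pieces for parameters $\mu_k \to 0$.
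On the corresponding slabs we normalize $G$ to be the identity at the basepoint.
The shape operator $A$ of the orbits satisfies the Riccati equation
\begin{equation} \label{eq:Riccati}
 \partial_s A + A^2 = - \Rm (\cdot, \partial_s) \partial_s .
\end{equation}
A large eigenvalue of $A$ would blow up within a short distance in one of the two directions.
So away from the ends of the slabs, $A$ and its derivatives are bounded independently of $k$.
Hence $g^\infty_1$ has the form (\ref{eq:T2form}), and the translations lie in $\Gamma$.
By forward and backward uniqueness (\cite{CZ}, \cite{Kot}), the translations and the map $x \mapsto -x$ are isometries at all times.
This proves (b).

Let $\dim X = 2$ and fix a time, which we rescale to be $1$.
Given $r$, the ball of radius $r$ around $x_k$ lies in a single Seifert piece if $\mu$ is small and $k$ is large.
Indeed, a hyperbolic piece at bounded distance would force $\dim X = 3$, and near a torus piece there are balls that are $O(\mu)$-close to intervals.
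By O'Neill's formula, the bounds on the curvature of the base and of the fibers give $|\nabla Y_k| \leq C(\mu) |Y_k|$ for the generators $Y_k$ of the circle actions.
After normalization they converge to a nowhere vanishing Killing field $Y$.
Its flow lies in $\Gamma$, being the limit of powers of the deck transformations $\gamma_k$ given by the regular fibers.
It spans the Lie algebra of $\Gamma$, because two Killing fields that are everywhere parallel to each other are proportional.
So $X$ is the smooth limit of the bases.
Letting $r \to \infty$ we obtain $\area X \leq A_0$.
If $X$ is non-compact, then $\td X$ is a plane.
If $X$ is compact, then the same is true, because the aspherical manifold $M$ is Seifert fibered over $X$.

For the two remaining bounds we return to the parameter $\mu_0$.
Every $p \in N$ is a limit of points above Seifert pieces or of points above torus pieces.
In the first case we have just seen that $|\nabla Y| \leq C(\mu_0) |Y|$ at $p$.
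Moreover, by volume comparison the unit ball around the image of $p$ in $X$ has area $\geq c(\mu_0)$.
In the second case $\gamma_k$ preserves the slab, because its displacement goes to zero.
So $\gamma_k^2$ is a translation of the slab, and $Y$ is a limit of translation fields.
This again gives $|\nabla Y| \leq C(\mu_0) |Y|$.
The quotient of the limiting slab by the flow of $Y$ contains a strip through the image of $p$ that is uniformly bilipschitz to $[0,1] \times \IR$.
This strip lies in the cover $N / \exp (\IR Y)$ of $X$.
So in both cases the unit balls of $\td X$ have area bounded from below.
The curvature of $\td X$ is bounded by O'Neill's formula, and the bound on the injectivity radius follows.

Finally, in case (II) the comparison metrics lift to metrics $ds^2 + G(s)$ on $\IR \times \IR^2$; note that left-invariant metrics on Nil are of this form.
So we can argue as for (b).
Case (I) is clear, since convergence to a flat metric is exponentially fast (\cite{GIK}).
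\end{proof}

\section{The main tools} \label{sec:tools}
\subsection{A Harnack inequality for flows with two translational symmetries}
Consider a complete Ricci flow of the form (\ref{eq:T2form}), defined for $t \in (0, \infty)$, with $|{\Rm}| \leq Ct^{-1}$.
Let $s$ denote arclength in the $y$-direction and set
\[ A = \tfrac12 G^{-1} \partial_s G, \qquad B = \partial_s A, \qquad H = \tr A . \]
The endomorphisms $A$ and $B$ are self-adjoint with respect to $G$, and we use the inner product $\langle A, B \rangle = \tr AB$.
Since $x \mapsto -x$ is an isometry, the curvature operator is block diagonal.
For a unit vector $v$ tangent to an orbit,
\begin{equation} \label{eq:T2curv}
\begin{aligned}
 \sec (\partial_s, v) &= - \langle (B + A^2) v, v \rangle, & \quad \sec (\IR^2) &= - \det A, \\
 \Ric (v,v) &= - \langle (B + HA) v, v \rangle, & \Ric (\partial_s, \partial_s) &= - \partial_s H - |A|^2 .
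\end{aligned}
\end{equation}

\begin{Proposition} \label{Prop:Harnack}
Set $a = \sqrt{2t} A$, $b = 2t B$ and $w = 1 - |a|^2$.
Then $w \geq 0$, and for every self-adjoint endomorphism $\Pi$ with $|\Pi| = 1$
\begin{equation} \label{eq:Harnack}
 \langle b, \Pi \rangle^2 \leq w \big( 1 - \langle a, \Pi \rangle^2 \big) .
\end{equation}
\end{Proposition}

\begin{proof}
By (\ref{eq:Riccati}) and Shi's estimates, $A$ and its derivatives are bounded on compact time-intervals.
After pulling back by the diffeomorphisms generated by $-H \partial_s$, the flow becomes
\[ \tfrac12 G^{-1} \partial_t G = B, \qquad \partial_t \, ds = |A|^2 ds . \]
We use the connection $\nabla = d + \theta$, $\theta = \frac12 G^{-1} dG$, over the $(y,t)$-plane.
It preserves $G$ and satisfies $B = \nabla_s A$.
Since $d \theta = - 2 \theta \wedge \theta$, we have $d^\nabla \theta = 0$, and the curvature of $\nabla$ is $- \theta \wedge \theta$.
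So for every endomorphism field $F$
\begin{equation} \label{eq:Aevol}
\begin{aligned}
 \nabla_t A &= \nabla_s^2 A - |A|^2 A, \\
 \nabla_t \nabla_s F &= \nabla_s \nabla_t F - |A|^2 \nabla_s F - [[B,A],F] .
\end{aligned}
\end{equation}
Hence $(\partial_t - \partial_s^2) |A|^2 \leq - 2|A|^4$, and the maximum principle gives $|A|^2 \leq \frac1{2t}$, as in \cite[section 3]{LS}.

Fix $t_0 > 0$ and set $\tau = t - t_0$.
We will prove (\ref{eq:Harnack}) for $t > t_0$, with $2t$ replaced by $2\tau$ in the definitions of $a$, $b$ and $w$.
The proposition then follows by letting $t_0 \to 0$.
The advantage is that now $w \geq t_0 / t > 0$.

Set $\partial_r = \sqrt{2\tau} \, \partial_s$ and $\Box = 2 \tau \nabla_t - \nabla_r^2$, and denote $\nabla_r$ by a subscript.
Then $b = a_r$, and (\ref{eq:Aevol}) becomes
\[ \Box a = wa, \qquad \Box F_r = (\Box F)_r + w F_r - [[b,a],F] . \]
Let $z = \sqrt w$ and consider the unit vector $n = (a, z)$.
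Define
\[ m = |n_r|^2 = |b|^2 + z_r^2 \qquad \text{and} \qquad P = m - w . \]
We claim that $P \leq 0$.
First,
\[ \Box w = - 2w(1-w) + 2|b|^2 = 2w^2 + 2P - 2z_r^2 . \]
Since $\Box w = 2z \Box z - 2 z_r^2$, this gives $\Box z = wz + P/z$.
So $\Box n = wn + (0, P/z)$ and
\[ \Box n_r = 2w n_r + w_r n + \big( {-[[b,a],a]}, \, (P/z)_r \big) . \]
We have $\langle n, n_r \rangle = 0$ and $\langle [[b,a],a], b \rangle = |[a,b]|^2 \geq 0$.
Thus
\[ \Box m \leq 4wm + 2 z_r (P/z)_r - 2 |n_{rr}|^2 . \]

Consider now a point at which $P > 0$, so that $m > w$.
The components of $n_{rr}$ along the orthogonal vectors $n$ and $n_r$ show that
\[ |n_{rr}|^2 \geq m^2 + \frac{m_r^2}{4m}, \qquad \text{where} \quad m_r^2 = (P_r + 2 z z_r)^2 \geq 4 z z_r P_r + 4 w z_r^2 . \]
Combining these inequalities with the equation for $w$, we obtain
\[ \Box P \leq \Big( \frac{2z_r}{z} - \frac{2 z z_r}{m} \Big) P_r - 2P^2 - 2P + 2 z_r^2 P \Big( \frac1m - \frac1w \Big) . \]
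The last three terms are non-positive.
On the set $\{ P > 0 \}$, both $P$ and the coefficient of $P_r$ are bounded on bounded time-intervals.
Moreover, $P \to -1$ uniformly as $\tau \to 0$.
So $P \leq 0$ by the maximum principle.

Finally, $n_r$ is orthogonal to $n$, and the component of $(\Pi, 0)$ orthogonal to $n$ has squared length $1 - \langle a, \Pi \rangle^2$.
Hence $\langle b, \Pi \rangle^2 \leq m (1 - \langle a, \Pi \rangle^2)$, and (\ref{eq:Harnack}) follows from $m \leq w$.
\end{proof}

\begin{Corollary} \label{Cor:T2}
The flow satisfies $|{\sec}| \leq \frac1{2t}$ and $\Ric \geq - \frac{3}{4t}$.
\end{Corollary}

\begin{proof}
Extend $v$ to an orthonormal basis of the tangent space of the orbit and write $a = (a_{ij})$, $b = (b_{ij})$.
By (\ref{eq:Harnack}) for $\Pi = v \otimes v$,
\[ |b_{11}| \leq \tfrac12 (w + 1 - a_{11}^2) = 1 - a_{11}^2 - a_{12}^2 - \tfrac12 a_{22}^2 . \]
So $|b_{11} + a_{11}^2 + a_{12}^2| \leq 1$.
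Also $|{\det a}| \leq \frac12 |a|^2 \leq \frac12$.
By (\ref{eq:T2curv}), this proves the first bound.
Next,
\[ b_{11} + a_{11} \tr a \leq 1 - \tfrac12 a_{22}^2 + a_{11} a_{22} \leq 1 + \tfrac12 a_{11}^2 \leq \tfrac32 . \]
Lastly, (\ref{eq:Harnack}) for $\Pi = \operatorname{id} / \sqrt2$ gives $\tr b + |a|^2 \leq \sqrt{2w} + 1 - w \leq \frac32$.
\end{proof}

\begin{Example} \label{Ex:solitons} \rm
Let $\Pi_1, \Pi_2$ be orthonormal diagonal matrices, let $0 < c \leq 1$ and set
\[ a = \tanh (cr) \, \Pi_1 + \sqrt{1 - c^2} \, \sech (cr) \, \Pi_2, \qquad \xi = - c \tanh (cr) . \]
Then $w = c^2 \sech^2 (cr) = - \xi_r$ and $\xi a_r = a_{rr} + wa$.
So $a$ defines an expanding soliton on $\IR \times \IR^2$, and on it $P \equiv 0$ (with $t_0 = 0$).
For $c = 1/\sqrt2$ and $\Pi_1 = \operatorname{id} / \sqrt2$ we have $\Ric (\partial_s, \partial_s) = - \frac3{4t}$ at $r = 0$.
\end{Example}

\subsection{Rigidity of flows over orbifolds of controlled area}
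In this subsection we consider a limit as in Proposition \ref{Prop:limits}(c).
The quantities $h$, $du$ and $\phi^2$ descend to $X$, and we use the equations (\ref{eq:reduced}).
By (\ref{eq:Sbounds}) and Shi's estimates, $R$, $du$, $\phi$ and all their derivatives are bounded with respect to $t^{-1} h$, uniformly in $t$ (here $\phi$ is rescaled to $\sqrt t \phi$).
As $X$ is complete and has finite area, the divergence theorem holds for bounded vector fields with bounded divergence.
This justifies the integrations by parts below.
In particular,
\[ \kappa = - \int_X R \, dV \]
does not depend on $t$, because the variation of $R \, dV$ on a surface is a divergence.

The first lemma is a local version of this Gau\ss-Bonnet identity.

\begin{Lemma} \label{Lem:GB}
There is a constant $C$ such that for every $t$ and every Lipschitz function $\psi : X \to [0,1]$ we have, with respect to $t^{-1} h$,
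\[ - \int_X R \psi \, dV \leq \kappa + C \int_X |\nabla \psi| \, dV . \]
\end{Lemma}

\begin{proof}
By uniformization of $\td X$, we can write the metric as $e^{2v} h_0$, where $h_0$ is a complete hyperbolic or flat metric on $X$.
So $R \leq - 2 \triangle v$.

We claim that $|\nabla v| \leq C$.
Since $\td X$ has bounded geometry, each $p \in \td X$ is the center of a conformal chart $\zeta$ of uniform radius $r_0$ in which the logarithm of the conformal factor is uniformly bounded in $C^1$.
Let $\Phi$ be a uniformizing map onto the unit disk or the plane with $\Phi (p) = 0$.
Up to a constant factor, $h_0$ equals $|\Phi'|^2 (1 - |\Phi|^2)^{-2} |d\zeta|^2$ or $|\Phi'|^2 |d\zeta|^2$.
As $\Phi$ is univalent, Bieberbach's inequality gives $|\Phi'' / \Phi'| (p) \leq 4 / r_0$.
This proves the claim.

Multiplying $R \leq - 2 \triangle v$ by $1 - \psi$ and by cutoff functions exhausting $X$, and integrating by parts, we obtain $\int R (1 - \psi) \, dV \leq C \int |\nabla \psi| \, dV$.
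\end{proof}

\begin{Proposition} \label{Prop:rigid}
We have $du \equiv 0$, $\phi \equiv 0$ and $R \equiv - t^{-1}$.
\end{Proposition}

\begin{proof}
Fix $t_1 > 0$.
Let $\rho = e^{-f}$ be the bounded solution of
\[ \partial_t (\rho \, dV) = - (\triangle \rho) \, dV, \qquad t \in (0, t_1], \]
that equals $(\area_{t_1} X)^{-1}$ at time $t_1$.
On compact time-intervals, $f$ and its derivatives are bounded.
Consider the probability measures $d\nu = \rho \, dV$, and write $\Vert \cdot \Vert$ for the norm of $L^2 (\nu)$ and $\triangle_f = \triangle - \nabla f \cdot \nabla$.
Following \cite[section 4]{Lot1}, set
\begin{gather*}
 \mathcal{F} = \int \big( |\nabla f|^2 + R - |\nabla u|^2 - \tfrac12 \phi^2 \big) d\nu, \qquad \mathcal{N} = \int \log \rho \, d\nu, \\
 \mathcal{W} = t \mathcal{F} + \mathcal{N} + \log t, \qquad T_0 = \tfrac12 (R - \phi^2) h - du \otimes du + \nabla^2 f .
\end{gather*}
Then $\mathcal{F}$ is Perelman's functional for $g$ and the potential $f + u$, integrated over the orbit space.
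The horizontal and vertical parts of $\Ric_g + \nabla^2 (f+u)$ are $T_0$ and $\frac12 \phi^2 - \triangle_f u$.
So Perelman's formula (\cite[1.1]{Per1}, \cite[section 4]{Lot1}) and a direct computation give
\[ \mathcal{F}' \geq 2 \Vert T_0 \Vert^2 + 2 \Vert \triangle_f u - \tfrac12 \phi^2 \Vert^2, \qquad \mathcal{N}' = \int \tr T_0 \, d\nu = \mathcal{F} - \tfrac12 \Vert \phi \Vert^2 . \]
From now on we compute all quantities at time $t$ with respect to the rescaled metric $t^{-1} h$, replacing $\rho$ by $t\rho$ and $\phi$ by $\sqrt t \phi$.
Set
\[ U = \tfrac12 (R + 1 - \phi^2) h - du \otimes du, \qquad T = U + \nabla^2 f . \]
The formulas above then become
\begin{gather}
 \mathcal{W} = \int \big( |\nabla f|^2 + R - |\nabla u|^2 - \tfrac12 \phi^2 + \log \rho \big) d\nu, \label{eq:W} \\
 t \mathcal{W}' \geq 2 \Vert T \Vert^2 + 2 \Vert \triangle_f u - \tfrac12 \phi^2 \Vert^2 + \tfrac12 \Vert \phi \Vert^2 . \label{eq:Wprime}
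\end{gather}
By Jensen's inequality, $\int \log \rho \, d\nu \geq - \log A_0$.
So $\mathcal{W}$ is bounded from below, and there are times $s_i \to 0$ at which $\Vert T \Vert$, $\Vert \phi \Vert$ and $\Vert \triangle_f u \Vert$ go to zero.
In the next two claims all limits are taken along this sequence.

\begin{Claim1}
$\Vert \nabla f \Vert$, $\Vert \nabla u \Vert$ and $\Vert R + 1 \Vert$ go to zero.
\end{Claim1}

\begin{proof}
Since $U$ is bounded, so are $\Vert \nabla^2 f \Vert$ and $\Vert \nabla f \Vert^2 = \int \triangle f \, d\nu$.
Using $\dv U = \frac12 d \tr U - (\triangle u) \, du$, we find
\[ \int U \cdot \nabla^2 f \, d\nu = \int \big( \tfrac12 \tr U \, \triangle_f f + \triangle u \, \nabla u \cdot \nabla f + U (\nabla f, \nabla f) \big) d\nu . \]
Bochner's formula for the measure $\nu$ yields
\[ \int |\nabla^2 f|^2 d\nu = \int \big( (\triangle_f f)^2 - \tfrac12 R |\nabla f|^2 + \tfrac12 |\nabla f|^2 \triangle_f f \big) d\nu . \]
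We add these identities and use $\tr T = \tr U + \triangle_f f + |\nabla f|^2$:
\begin{multline*}
 2 \int T \cdot \nabla^2 f \, d\nu = \int \big( \tr T \, \triangle_f f + (\triangle_f f)^2 \big) d\nu \\ + \int \big( 2 \triangle_f u \, \nabla u \cdot \nabla f + (1 - \phi^2) |\nabla f|^2 \big) d\nu .
\end{multline*}
The left hand side goes to zero, and the first integral on the right is at least $- \frac14 \Vert {\tr T} \Vert^2$.
The term containing $\triangle_f u$ goes to zero, because $\nabla u$ is bounded.
As $\phi$ and $\nabla \phi$ are bounded, also
\[ \int \phi^2 |\nabla f|^2 d\nu = \int \big( \phi^2 \triangle f + \nabla \phi^2 \cdot \nabla f \big) d\nu \to 0 . \]
Hence $\Vert \nabla f \Vert \to 0$.
Since $\nabla U$ is bounded, it follows that
\[ \Vert U \Vert^2 = \int \big( U \cdot T + \dv U \cdot \nabla f - U (\nabla f, \nabla f) \big) d\nu \to 0 . \]
The traceless part of $U$ has norm $|\nabla u|^2 / \sqrt2$, so $\Vert \nabla u \Vert \to 0$.
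Taking the trace now gives $\Vert R + 1 \Vert \to 0$.
\end{proof}

\begin{Claim2}
We have $\kappa > 0$ and $\lim_{t \to 0} \mathcal{W} \geq - 1 - \log \kappa$.
\end{Claim2}

\begin{proof}
Let $0 < \eta < \min \{ e^{-1}, A_0^{-1} \}$ and $\psi = \min \{ \rho / \eta, 1 \}$.
By Claim 1,
\[ \int \big( |\nabla \psi| + |R+1| \psi \big) dV \leq \eta^{-1} \int \big( |\nabla f| + |R+1| \big) d\nu \to 0 . \]
So Lemma \ref{Lem:GB} gives $\area \{ \rho \geq \eta \} \leq \int \psi \, dV \leq \kappa + o(1)$.
The set $\{ \rho \geq \eta \}$ has $\nu$-measure $m \in [1 - \eta A_0, 1]$.
Applying Jensen's inequality on this set, and $\rho \log \rho \geq \eta \log \eta$ on its complement, we obtain
\[ \int \log \rho \, d\nu \geq m \log \frac{m}{\kappa + o(1)} + A_0 \, \eta \log \eta . \]
The left hand side is bounded from above, because $\mathcal{W} \leq \mathcal{W}(t_1)$.
So $\kappa > 0$.
Letting first $i \to \infty$ and then $\eta \to 0$, we get $\liminf \int \log \rho \, d\nu \geq - \log \kappa$.
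By Claim 1, the other terms in (\ref{eq:W}) converge to $-1$.
\end{proof}

At time $t_1$ the density $\rho$ is constant.
If $\mathcal{A}$ denotes the rescaled area at this time, then
\[ \mathcal{W} (t_1) = - \frac{\kappa}{\mathcal{A}} - \log \mathcal{A} - \frac1{\mathcal{A}} \int \big( |\nabla u|^2 + \tfrac12 \phi^2 \big) dV \leq - 1 - \log \kappa . \]
By Claim 2 and monotonicity, equality holds and $\mathcal{W}$ is constant.
So $du$ and $\phi$ vanish at time $t_1$.
By (\ref{eq:Wprime}) also $T = 0$, which means $R = -1$ in the rescaled metric.
As $t_1$ was arbitrary, the proof is complete.
\end{proof}

\section{The main argument} \label{sec:main}
\begin{proof}[Proof of Theorem \ref{Thm:Seifert}]
Apply Propositions \ref{Prop:limits}(c) and \ref{Prop:rigid}.
The vanishing of $du$ and $\phi$ means that $Y$ is parallel, so the limit splits locally.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
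Choose $\delta(t)$ as in Theorem \ref{Thm:Bamler}.
It suffices to consider each of the finitely many components $(M, (g_t))$ that remain after the last surgery.
If (\ref{eq:main}) were false, then there would be points $x_k$ and times $t_k \to \infty$ at which one of the inequalities $t |{\sec}| \leq \frac12$, $t \Ric \geq - \frac34$ fails by a fixed amount.
It would then fail in the limit given by Proposition \ref{Prop:limits}.
But both inequalities hold in case (a), by Corollary \ref{Cor:T2} in case (b), and by Proposition \ref{Prop:rigid} in case (c).

Assume now that the geometric decomposition of $M$ has a Seifert piece with hyperbolic base.
Then we are in case (III) of Theorem \ref{Thm:Bamler}.
By uniqueness of the geometric decomposition, $M$ is not a union of hyperbolic and torus pieces.
So for fixed $\mu$ there is a Seifert piece at all large times.
Basepoints in these pieces have $2$ dimensional limits, and by Theorem \ref{Thm:Seifert} the minimum of $t \sec$ at these points converges to $-\frac12$.
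\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:immortal}]
After passing to the orientation cover and rescaling, Theorem \ref{Thm:main} applies and gives (\ref{eq:main}).

Fix $\ell > 0$.
We claim that for large $t$ every minimizing geodesic $\gamma$ of length $\ell$ in $(M, \hat g_t)$ satisfies
\[ - \int_\gamma \Ric (\gamma', \gamma') \, ds \leq \tfrac12 \ell + 3 . \]
Otherwise, lifts of counterexamples converge to a geodesic in $(N, g_1^\infty)$ that minimizes the distance between two $\Gamma$-orbits.
In cases (a) and (c) of Proposition \ref{Prop:limits} we have $\Ric \geq - \frac12$.
In case (b) the geodesic is tangent to $\partial_s$.
Since $|A|^2 \leq \frac12$ and $|H| \leq 1$, the integral is at most $\frac12 \ell + 2$ by (\ref{eq:T2curv}).
This proves the claim.

Cut any minimizing geodesic into such segments and a remainder of length $< \ell$.
We find that $d(t) = \diam_t M$ satisfies, in the sense of forward difference quotients,
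\[ d' \leq \big( \tfrac12 + 3 \ell^{-1} \big) t^{-1} d + C \ell \, t^{-1/2} . \]
So $d = O(t^{1/2 + 3/\ell})$ for every $\ell$.
\end{proof}

\section{Ricci flows with large diameter} \label{sec:example}
\subsection{The initial metric and pointwise estimates}
It suffices to prove Theorem \ref{Thm:example} when the base $\Sigma$ has genus $2$.
Indeed, the bundle of Euler number $e$ over a surface of genus $\mathsf{g}$ covers the bundle of Euler number $(\mathsf{g}-1) e$ over the same surface.
The latter covers the bundle of Euler number $e$ over $\Sigma$, and both conclusions pass to finite covers.

In this section $c$ and $C$ denote positive universal constants.
We choose a small universal $\alpha > 0$, and then $\ell, \beta \in (0, \alpha^2)$ small depending on $\alpha$.

Let $h$ be a metric on $\Sigma$ with $R = -1$ that has a separating simple closed geodesic of length $\ell$.
Let $r$ be the signed distance to this geodesic.
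Fix a smooth, odd, monotone function $\chi$ with $\chi = 1$ on $[1, \infty)$, and set $u = \alpha \chi (r)$.
By the collar lemma, $|\nabla^j u| \leq C_j \alpha$ and $\area \{ |r| \leq 1 \} \leq C \ell$.
Let $\omega$ be a connection form on $M$ whose curvature is a constant multiple of $dV$.
Multiplying $\omega$ by a small constant, we can arrange that the metric $h + e^{2u} \omega^2$ has $|\phi| \leq \beta$ and $|\nabla^j \phi| \leq C_j \beta$.

We start the Ricci flow from this metric at time $t = 1$; the shift in time does not affect the conclusions.
We use the equations (\ref{eq:reduced}).
From now on $h$ and $\phi$ denote the rescaled quantities $t^{-1} h$ and $\sqrt t \phi$, and a dot denotes $t \partial_t$.
Set
\[ q = |\nabla u|^2, \qquad Z = R + 1 - q, \qquad \eta = \beta t^{-1/4} . \]
Then
\begin{equation} \label{eq:rescaled}
\begin{aligned}
 \dot h &= - (R + 1 - \phi^2) h + 2 \, du \otimes du, \qquad (dV)^{\displaystyle\cdot} = - (Z - \phi^2) \, dV, \\
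 \dot u &= \triangle u - \tfrac12 \phi^2, \\
 \dot \phi &= \triangle \phi + \big( \tfrac12 + R + 2 \triangle u - 2q - \tfrac32 \phi^2 \big) \phi, \\
 \dot Z &= \triangle Z - Z + Z^2 + q^2 + 2 (\triangle u)^2 + \mathcal{E},
\end{aligned}
\end{equation}
where $\mathcal{E} = - \triangle \phi^2 + \nabla u \cdot \nabla \phi^2 - (R - q) \phi^2$.
For $\phi = 0$ the last equation is \cite[(2.16)]{LS}.

\begin{Lemma} \label{Lem:pointwise}
The flow exists for all $t \geq 1$ and satisfies
\begin{gather*}
 |u| \leq 2 \alpha, \qquad |\nabla u| + |\nabla^2 u| \leq C \alpha, \qquad |\phi| + |\nabla \phi| + |\nabla^2 \phi| \leq C \eta, \\
 |Z| + |R + 1| \leq C \alpha^2, \qquad Z \geq - C t^{-1/4} .
\end{gather*}
\end{Lemma}

\begin{proof}
Consider the maximal time-interval $[1, T)$ on which the flow exists and
\begin{equation} \label{eq:bootstrap}
 |R + 1| + |\nabla u| + |\nabla^2 u| + |\phi| + |\nabla \phi| < \tfrac1{100} .
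\end{equation}
There the curvature of the rescaled $3$ dimensional metric is universally bounded.
By Shi's estimates, the bounds on the initial data and subsection \ref{subsec:eqns}, so are all derivatives of $R$, $du$ and $\phi$.
We can therefore apply linear parabolic estimates to the equations for $\phi$ and $u$.
Their constants are universal, since we can work in the charts given by the exponential map.

The zeroth order coefficient in the equation for $\phi$ is less than $- \frac14$.
So $|\phi| \leq \eta$ and $|\nabla^j \phi| \leq C_j \eta$.
It follows that $|u| \leq \alpha + C \beta^2 \leq 2 \alpha$, and hence that $|\nabla u| + |\nabla^2 u| \leq C \alpha$.
Now $|\mathcal{E}| \leq C \eta$ and $|Z| \leq \frac1{50}$, and initially $|Z| \leq C \alpha^2$.
The maximum principle applied to the equation for $Z$ gives $|Z| \leq C \alpha^2$ and $Z \geq - C t^{-1/4}$.
For small $\alpha$ these estimates improve (\ref{eq:bootstrap}).
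So $T = \infty$.
\end{proof}

\subsection{The pinching of the collar}
By Gau\ss-Bonnet and Lemma \ref{Lem:pointwise}, the area of $(\Sigma, h)$ stays bounded.
Set $\ov u = u / \alpha \in [-2,2]$ and
\begin{gather*}
 E = \int q \, dV, \qquad Q = \int \big( q^2 + 2 (\triangle u)^2 \big) dV, \qquad I = \int |Z| \, dV, \\
 \Var = \min_{x \in \IR} \int (\ov u - x)^2 dV .
\end{gather*}
From (\ref{eq:rescaled}) and Lemma \ref{Lem:pointwise} we obtain, for almost all $t$,
\begin{equation} \label{eq:integrals}
\begin{gathered}
 \dot E \leq - Q + C \eta, \qquad \dot I \leq - \tfrac12 I + Q + C \eta, \\
 (\Var)^{\displaystyle\cdot} \geq - C \alpha^{-2} (E + I + \eta) .
\end{gathered}
\end{equation}
The following lemma is the key step.
It says that as long as $u$ is far from being constant, its energy is dissipated at a definite rate, however thin the collar may be.

\begin{Lemma} \label{Lem:key}
If $\Var \geq 1$ and $E \leq c \alpha^2$, then $Q \geq c \alpha^2 E$.
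\end{Lemma}

\begin{proof}
Let $0 = \lambda_0 < \lambda_1 \leq \lambda_2 \leq \ldots$ be the eigenvalues of $(\Sigma, h)$.
As $|R+1| \leq \frac1{100}$, the maximum principle shows that $h$ is $2$-bilipschitz to the conformal metric of scalar curvature $-1$.
On hyperbolic surfaces of genus $\mathsf{g}$, the eigenvalue $\lambda_{2 \mathsf{g} - 2}$ has a positive lower bound that only depends on $\mathsf{g}$ (\cite{SWY}).
So $\lambda_2 \geq c$.

There is a polynomial $p$ of degree $\leq 2$, with a coefficient vector of length $1$, such that $p (\ov u)$ is orthogonal to the first two eigenfunctions.
Writing $\ov E = \int |\nabla \ov u|^2 dV = \alpha^{-2} E$, we get
\begin{equation} \label{eq:psmall}
 \int p (\ov u)^2 dV \leq C \ov E .
\end{equation}
We claim that if $\ov E$ is sufficiently small, then $|p| + (p')^2 \geq c$ on $[-2,2]$.
Otherwise, there is a sequence of counterexamples in which $\ov E \to 0$ and $p$ converges to a non-zero multiple of $(x - x_0)^2$.
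By (\ref{eq:psmall}) we then have $\int (\ov u - x_0)^4 dV \to 0$, in contradiction to $\Var \geq 1$.

Integration by parts gives
\[ \int p' (\ov u)^2 |\nabla \ov u|^2 dV = - \int p (\ov u) \big( p' (\ov u) \triangle \ov u + p'' (\ov u) |\nabla \ov u|^2 \big) dV . \]
Together with the claim and (\ref{eq:psmall}), this implies
\[ \ov E \leq C \int |p (\ov u)| \big( |\triangle \ov u| + |\nabla \ov u|^2 \big) dV \leq C \ov E^{1/2} \Big( \int \big( (\triangle \ov u)^2 + |\nabla \ov u|^4 \big) dV \Big)^{1/2} . \]
So $\ov E \leq C \alpha^{-4} Q$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:example}]
Set $L = I + 2E$.
At time $1$ we have $L \leq C \ell$.
Moreover $\Var \geq 2$, because each side of the geodesic has area $4\pi$.
As long as the assumptions of Lemma \ref{Lem:key} hold, (\ref{eq:integrals}) gives
\[ \dot L \leq - \tfrac12 I - Q + C \eta \leq - c \alpha^2 L + C \eta . \]
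We may assume that $c \alpha^2 \leq \frac18$.
Then
\begin{equation} \label{eq:decay}
 L \leq C (\ell + \beta) \, t^{- c \alpha^2} \qquad \text{and} \qquad \Var \geq 2 - C \alpha^{-4} (\ell + \beta) .
\end{equation}
If $\ell$ and $\beta$ are small enough, then these bounds improve the assumptions of Lemma \ref{Lem:key}.
Hence they hold for all $t \geq 1$.

It follows that $\lambda_1 \leq \alpha^{-2} E / \Var \leq t^{- c \alpha^2}$.
On the other hand, a closed surface with $R \geq -2$ and diameter $d$ satisfies $\lambda_1 \geq c d^{-2} e^{-Cd}$ (\cite{LY}).
So the diameter of $(\Sigma, h)$ is at least $c \alpha^2 \log t$ for large $t$.
The projection $M \to \Sigma$ does not increase distances.
Undoing the rescaling, we obtain the first assertion.

For the second assertion, assume that $t \Ric_t \geq - \frac12 - \alpha^2$ for all $t \geq t_1$.
By (\ref{eq:Richor}) and Lemma \ref{Lem:pointwise},
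\[ \nabla^2 u \leq \big( \tfrac12 (R + 1) + \alpha^2 \big) h \leq C \alpha^2 h . \]
Along the geodesic starting at any point in the direction of $- \nabla u$, we therefore have $- 4 \alpha \leq - |\nabla u| s + C \alpha^2 s^2$ for all $s > 0$.
So $q \leq C \alpha^3$ for $t \geq t_1$.

The Dirichlet integral of a fixed function is conformally invariant.
So by (\ref{eq:rescaled}) it changes between the times $t_1$ and $t$ by a factor of at most $(t / t_1)^{C \alpha^3}$.
Since $Z - \phi^2 \geq - C t^{-1/4}$, we also have $dV_t \leq C \, dV_{t_1}$.
Applying the Poincar\'e inequality of $h (t_1)$ to the function $\ov u (\cdot, t)$, we conclude that
\[ 1 \leq \Var (t) \leq C \lambda_1 (h(t_1))^{-1} (t / t_1)^{C \alpha^3} \alpha^{-2} E(t) . \]
If $\alpha$ was chosen so small that $C \alpha^3 < c \alpha^2$, then this contradicts (\ref{eq:decay}) as $t \to \infty$.
Hence $\liminf_{t \to \infty} t \min \Ric_t \leq - \frac12 - \alpha^2$.
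\end{proof}

\end{document}
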